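\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Quasilinear Schr\"odinger equations]{Quasilinear Schr\"odinger equations: small amplitude singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth solutions of defocusing quasilinear Schr\"odinger equations can become singular in finite time while their amplitude stays small. This happens in all sufficiently high dimensions for every equation in a natural Hamiltonian class whose dispersion depends to first order on $|u|^2$. The metric remains nontrapping and close to the Euclidean one, and the gradient blows up at the parabolic rate. For suitable coefficients, bounded solutions form the same singularity in each dimension $d\ge3$. This gives blow-up for an Euler--Korteweg system with density bounded above and below.
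\end{abstract}

\maketitle

\section{Introduction}

We study the breakdown of smooth solutions $u:I\times\R^d\to\C$ to the quasilinear Schr\"odinger equations
\begin{equation}\label{eq}
iu_t+\p_j\big(a(\rho)\p_ju\big)=\big(a'(\rho)|\nabla u|^2-2b(\rho)\Delta\rho-b'(\rho)|\nabla\rho|^2\big)u,\qquad \rho=|u|^2 .
\end{equation}
Throughout, $a,b:[0,\infty)\to\R$ are smooth and satisfy
\begin{equation}\label{ell}
a(0)=1,\qquad a>0,\qquad a+4\rho b>0 .
\end{equation}
The flow conserves the mass and the Hamiltonian
\[
H(u)=\int a(\rho)|\nabla u|^2+b(\rho)|\nabla\rho|^2\,dx .
\]
By \eqref{ell} this energy is positive, so the problem is defocusing. High frequency waves obey the dispersion relation $c(\rho)|\xi|^2$, where $c=\sqrt{a(a+4\rho b)}$. We call the equation \emph{genuinely quasilinear} if
\begin{equation}\label{gq}
\gamma:=c'(0)=a'(0)+2b(0)\ne0 .
\end{equation}

When $b=0$, equation \eqref{eq} belongs to the divergence form class of Marzuola--Metcalfe--Tataru \cite{MMT1}, with metric $g^{jk}=a(|u|^2)\delta^{jk}$. A second family arises from $a=1$, $2b=(h')^2$, namely
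\begin{equation}\label{film}
iu_t+\Delta u+h'(|u|^2)\,\Delta h(|u|^2)\,u=0 .
\end{equation}
The choice $h(\rho)=\rho$ is the quasilinear term of the superfluid film model, and $h(\rho)=\sqrt{1+\rho}$ occurs in laser--plasma interaction; see \cite{Pop,CJS}. If $a=1$ and $u=\sqrt\rho\,e^{i\phi}$ has no zeros, then $\rho$ and $\mathbf v=2\nabla\phi$ solve the pressureless Euler--Korteweg system
\begin{equation}\label{EK}
\rho_t+\operatorname{div}(\rho\mathbf v)=0,\qquad
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=\nabla\big(K\Delta\rho+\tfrac12K'|\nabla\rho|^2\big)
\end{equation}
with capillarity $K(\rho)=\rho^{-1}+4b(\rho)$.

The local theory for general quasilinear Schr\"odinger equations began with Kenig--Ponce--Vega \cite{KPV}. It was brought to translation invariant, low regularity spaces in \cite{MMT1,MMT2} for small data, and in \cite{MMT3,PT} for large nontrapping data. For \eqref{film} and \eqref{EK} we refer to \cite{Pop,CJS,BDD}. In dimension $d\ge3$, cubic equations in the divergence form class are globally well-posed for data which are small in $H^s$, $s>\frac{d+1}2$ \cite{IT,IPT}. For the skew mean curvature flow, small data global well-posedness has recently been obtained in the critical Besov space \cite{SZZ}.

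These results leave open a basic question. A bounded solution of a semilinear equation $iu_t+\Delta u=f(u)$ stays smooth, whereas a quasilinear hyperbolic equation can form a shock at small amplitude. Which of these is the right model for \eqref{eq}? In other words, can regularity be lost while the solution stays bounded and the metric stays elliptic and nontrapping?

The singularities known to us are of a different kind. Virial arguments for \eqref{film} need an added focusing term \cite{CJS}. Blow-up for defocusing semilinear equations was proved by Tao \cite{Tao} for a system with a specially designed potential, and by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} for scalar equations. Closest to the present work is the recent construction \cite{OAI} of stable self-similar blow-up for a large power in dimension twelve. In all of these defocusing examples the amplitude is unbounded. Schr\"odinger maps can blow up by concentrating a harmonic sphere \cite{MRR}, which is a large amplitude effect in a semilinear equation. They also have small self-similar solutions \cite{GSZ}, but these are not of finite energy.

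To state our results, we say that a bounded solution $u\in u_\infty+C^\infty([-T,0);H^\infty)$, with $u_\infty$ a constant, \emph{forms a spiral singularity} if the following hold as $t\to0$:
\begin{itemize}
\item $u(t)\to u_*$ in $C^\infty_{loc}(\R^d\setminus\{0\})$, where $u_*(x)=A|x|^{2i\beta}$ near the origin, with $A\in\C$ and $\beta\in\R$ both nonzero.
\item $|t|^{1/2}\|\nabla u(t)\|_{L^\infty}$ has a finite, positive limit.
\item $\|u(t)-u_\infty\|_{H^s}$ is bounded for $s<\frac d2$ and tends to infinity for $s\ge\frac d2$.
\end{itemize}
Thus a smooth solution of finite energy develops a discontinuity at a point. Our main theorem shows that in high dimensions genuine quasilinearity is enough to cause this.

\begin{thm}\label{t1}
Let $a,b$ be real analytic near $\rho=0$ and satisfy \eqref{ell}, \eqref{gq}. Then there exist $d_0$ and $C$ such that, for every $d\ge d_0$, equation \eqref{eq} has a radial solution $u\in C^\infty([-T,0);H^\infty(\R^d))$ which forms a spiral singularity and satisfies
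\begin{equation}\label{small}
|u|+|x||\nabla u|\le Cd^{-1/4}\qquad\text{on }[-T,0)\times\R^d .
\end{equation}
\end{thm}

The theorem applies, for instance, to $iu_t+\Delta u+u\Delta|u|^2=0$. By \eqref{small} we have $|c-1|+|x\cdot\nabla_xc|\lesssim d^{-1/2}$. Hence $x\cdot\xi$ increases along the bicharacteristics of $c|\xi|^2$, and the metric is uniformly nontrapping up to the singular time.

If we are free to choose the coefficients, then we can reach the physical dimension.

\begin{thm}\label{t2}
For every $d\ge3$ there is a smooth function $h$ with $h'>0$ such that \eqref{film} has a radial solution $u\in C^\infty([-T,0);H^\infty(\R^d))$ which forms a spiral singularity.
\end{thm}

The restriction $d\ge3$ is necessary for this type of singularity, since $|x|^{2i\beta}$ has infinite energy near the origin when $d\le2$.

In both theorems one may instead take $u_\infty\neq0$, with $|u|$ bounded away from zero. Then $u-u_\infty$ solves a problem with quadratic interactions, as in \cite{MMT1}. For $a=1$ this gives solutions of \eqref{EK} whose velocity blows up with neither vacuum nor concentration of the density.

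The scaling $u(\lambda^2t,\lambda x)$ preserves \eqref{eq} and \eqref{small}. So the data in both theorems can be made arbitrarily small in $H^s$ for any $s<\frac d2$, with arbitrarily short life span. We do not estimate $d_0$, allow an additional term $f(|u|^2)u$, or address stability. For a prescribed equation, such as the superfluid film equation, the problem remains open in low dimensions.

We now outline the proof of Theorem \ref{t1}. A self-similar profile which is smooth at the origin generally has an oscillatory tail, and removing this tail is one complex condition on two real parameters. For large $d$ the condition is decided near a complex turning point, where even a small quasilinear term has an effect of order one. The limiting equation there is
\begin{equation}\label{inner}
W''-\zeta W'+\mu W=\kappa WW' .
\end{equation}
We need a solution $W\sim\zeta^\mu$ in a region containing a half-plane, with $\mu$ purely imaginary. We cannot compute one. However, $W=1/\zeta$ is a solution for $(\mu,\kappa)=(-1,-2)$, and a subharmonicity argument carries existence from $\mu=-1$ to the imaginary axis. A degree argument then returns to finite $d$.

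Several ingredients come from elsewhere. Inner equations at complex singularities go back to Kruskal--Segur \cite{KS}, and the use of an extra unknown to meet a solvability condition is modeled on Beale \cite{Bea}. The subharmonicity argument is in the tradition of Hartogs. Choosing the nonlinearity to fit the profile, as we do for Theorem \ref{t2}, follows the philosophy of \cite{Tao}. Solving backward from the singular time is an idea of Merle \cite{Mer}.

Section \ref{s2} derives the profile equation and introduces the function spaces. Section \ref{s3} contains the linear and nonlinear estimates in these spaces, and Section \ref{s4} constructs the profiles. In Section \ref{s5} we prove energy estimates for \eqref{eq}. These are used in Section \ref{s6} to turn profiles into finite energy solutions.

\section{Function spaces and notations}\label{s2}

\subsection{Profiles}
Set $\tau=-t$. A \emph{profile} consists of a number $\beta\in\R\setminus\{0\}$ and a smooth radial function $U$ on $\R^d$ such that
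\[
u^{ss}=\tau^{i\beta}U(x/\sqrt\tau)
\]
solves \eqref{eq} for $\tau>0$, and
\begin{equation}\label{symb}
|\p^\alpha U(y)|\lesssim_\alpha\la y\ra^{-|\alpha|},\qquad \lim_{|y|\to\infty}|y|^{-2i\beta}U(y)=A\neq0 .
\end{equation}

\subsection{The profile equation}
Equation \eqref{eq} and its conjugate form a linear system for $\Delta u$ and $\Delta\bar u$, with determinant $c^2$. Solving it, we see that where $u\ne0$ the equation is equivalent to
\begin{equation}\label{solved}
\frac{iu_t+\Delta u}u=\rho\Big[f_1(\rho)\frac{iu_t}u+f_2(\rho)\overline{\Big(\frac{iu_t}u\Big)}+B\Big(\rho;\frac{\nabla u}u,\frac{\nabla\bar u}{\bar u}\Big)\Big].
\end{equation}
Here $\rho f_1=1-(a+2\rho b)c^{-2}$ and $f_2=2bc^{-2}$, while $B(\rho;p,q)$ is a linear combination of $p\cdot p$, $p\cdot q$, $q\cdot q$ with coefficients depending on $\rho$. Under the hypotheses of Theorem \ref{t1} all the coefficients are analytic near $\rho=0$, and
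\[
f_1(0)=\gamma .
\]

We use the variables
\[
\nu=\sqrt{\frac2d},\qquad \mu=i\beta,\qquad \zeta=\frac1\nu\Big(1+\frac{i|x|^2}{2d\tau}\Big),\qquad \theta=1-\nu\zeta,\qquad \tz=\frac2\nu-\zeta .
\]
Physical space corresponds to the half-line $1/\nu+i[0,\infty)$, which we call the \emph{axis}. On the axis $\tz=\bar\zeta$. For functions of $\zeta$ we have
\[
\tau\Delta=i(\nu^{-1}\p_\zeta-\theta\p_\zeta^2),\qquad \tau\nabla f\cdot\nabla g=-i\theta f'g',\qquad \tau\p_\tau=\nu^{-1}\theta\p_\zeta .
\]
Put $P=U'/U$, $Q=\bar U'/\bar U$ and $|U|^2=\nu r$, with derivatives taken in $\zeta$ along the axis. Then \eqref{solved} for $u^{ss}$ becomes
\begin{equation}\label{PQ}
\theta(P'+P^2)-\zeta P+\mu=r\big[f_1\,(\nu\mu+\theta P)+f_2\,(\nu\mu-\theta Q)+\nu\theta B(P,Q)\big],
\end{equation}
where the coefficients are evaluated at $\nu r$.

Given $k>0$, we look for $U$ in the form
\begin{equation}\label{ansatz}
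U=\sqrt{k\nu}\,\zeta^\mu\exp\Big(-\int_\zeta^{\zeta+i\infty}v\Big)
\end{equation}
with $v$ holomorphic. Let $\tilde v(\zeta)=-\overline{v(2/\nu-\bar\zeta)}$. Then $P$, $Q$, $r$ extend holomorphically off the axis as
\[
P=\frac\mu\zeta+v,\qquad Q=\frac\mu\tz+\tilde v,\qquad r=k\,\zeta^\mu\tz^{-\mu}\exp\Big(-\int_\zeta^{\zeta+i\infty}(v+\tilde v)\Big).
\]
Equation \eqref{PQ} now reads
\begin{equation}\label{veq}
\theta v'-\zeta v=N_\nu(v),
\end{equation}
with
\[
N_\nu(v)=\theta\Big(\frac\mu{\zeta^2}-P^2\Big)+r\Big[f_1\,\Big(\frac\mu\zeta+\theta v\Big)+f_2\,\Big(\frac\mu\tz-\theta\tilde v\Big)+\nu\theta B(P,Q)\Big].
\]

We also consider \eqref{veq} for $\nu=0$, where $\theta=1$ and
\[
N_0(v)=\frac\mu{\zeta^2}-P^2+\kappa WP,\qquad W=\zeta^\mu\exp\Big(-\int_\zeta^{\zeta+i\infty}v\Big).
\]
Since $P=W'/W$, this is exactly \eqref{inner}. In this case we allow $\kappa\in\C$ and
\[
\mu\in\mathcal S=\{0<|\mu|<2,\ \Re\mu<\tfrac14\}.
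\]

\subsection{The domains}
Fix $\vartheta=\pi/8$. Let $R$ be large, and let $\nu\ge0$ be small depending on $R$. Define
\[
\Omega_\nu=\Omega_\nu^R=\{\Im\zeta\ge\varphi_\nu(\Re\zeta)\},\qquad \varphi_0(x)=R-|x|\tan\vartheta .
\]
For $\nu>0$, the function $\varphi_\nu$ equals $\varphi_0$ for $x\le\frac1{2\nu}$, is affine on $[\frac1{2\nu},\frac1\nu]$, vanishes at $\frac1\nu$, and is symmetric about $\frac1\nu$. Thus $\Omega_\nu$ contains the axis and is invariant under $\zeta\mapsto2/\nu-\bar\zeta$. It agrees with $\Omega_0$ on any bounded set once $\nu$ is small.

Powers are defined using $\arg\zeta\in[-\vartheta,\pi+\vartheta]$ and $\arg\tz\in[-\pi-\vartheta,\vartheta]$. Since $\theta=1-\nu\zeta=\nu\tz-1$, on $\Omega_\nu$ we have
\begin{equation}\label{geom}
|\zeta|,|\tz|\ge R/2,\qquad |\theta|\lesssim R^{-1}\min(|\zeta|,|\tz|).
\end{equation}
For $\nu=0$ we read $\tz=\infty$ and $1/\nu=\infty$.

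\subsection{The $X$ and $Y$ spaces}
Let $\sigma=|\zeta|^{-1/2}+|\tz|^{-1/2}$. The Banach spaces $X$ and $Y$ consist of the functions which are continuous on $\Omega_\nu$, holomorphic in its interior, and have finite norm
\[
\|v\|_X=\sup|\zeta v|/\sigma,\qquad \|G\|_Y=\sup|G|/\sigma .
\]
The weight $\sigma$ is comparable to the modulus of a nonvanishing holomorphic function. Indeed, for $\nu>0$ one can take a square root of $(\zeta-(1-i)/\nu)/(\zeta\tz)$. We will also use
\[
\chi(\zeta)=\frac1{\zeta-\zeta_0},\qquad \zeta_0=i(R-R^{-1})\notin\Omega_\nu,\qquad \|\chi\|_Y\lesssim R^{3/2}.
\]

\section{Linear and nonlinear estimates}\label{s3}

Implicit constants in this section are independent of $R$ and $\nu$. The operator in \eqref{veq} has a one dimensional cokernel, which we fill using $\chi$.

\begin{prop}\label{lin}
Let $R$ be large and $0\le\nu\le\nu_0(R)$. For each $G\in Y$ there is a unique pair $(v,\lambda)\in X\times\C$ with
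\[
\theta v'-\zeta v=G-\lambda\chi .
\]
It satisfies $\|v\|_X+R^{3/2}|\lambda|\lesssim\|G\|_Y$.
\end{prop}

\begin{proof}
We use the integrating factor $w=\theta^{1/\nu^2}e^{\zeta/\nu}$ for $\nu>0$, and its limit $w=e^{-\zeta^2/2}$ for $\nu=0$. It satisfies $w'/w=-\zeta/\theta$.

\emph{Step 1: monotonicity.} Orient $\p\Omega_\nu$ by increasing $x=\Re\zeta$. Let $e$ be the unit tangent and $\p_e$ the arclength derivative. Then $\p_e\log|w|=-\Re(e\zeta/\theta)$. We claim that
\begin{equation}\label{mono}
|\p_e\log|w||\gtrsim|\zeta/\theta|,
\end{equation}
and that $|w|$ increases for $x<0$, decreases for $0<x<1/\nu$, and increases for $x>1/\nu$. Note that $\arg\theta\in[-\vartheta/2,\vartheta]$ on the part of the boundary where $x<1/\nu$. There are four cases.
\begin{itemize}
\item If $x<0$, then $e=e^{i\vartheta}$ and $\arg\zeta\in[\frac\pi2,\pi+\vartheta]$. Where $\arg\zeta\le\frac{3\pi}4$ we have $|\zeta|\le2R$, so that $\arg\theta=O(\nu R)$. Hence $\arg(e\zeta/\theta)\in[\frac\pi2+\frac\vartheta2,\pi+3\vartheta]$.
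\item If $0<x<\frac1{2\nu}$, then $e=e^{-i\vartheta}$ and $\arg\zeta\in[-\vartheta,\frac\pi2]$. Hence $\arg(e\zeta/\theta)\in[-3\vartheta,\frac\pi2-\frac\vartheta2]$.
\item If $\frac1{2\nu}<x<\frac1\nu$, then $e=\theta/|\theta|$ and $|\arg\zeta|\le\vartheta$.
\item If $x>\frac1\nu$, then $e$, $\zeta$ and $-\theta$ all have argument in $[-\vartheta,\vartheta]$.
\end{itemize}
Since $3\vartheta<\pi/2$, the claim follows.

Let $m=\sigma/|\zeta|$. By \eqref{geom}, $|\nabla\log m|\lesssim R^{-1}$ while $|\zeta/\theta|\gtrsim R$. Thus $|w|m$ is monotone on the same three arcs, and
\begin{equation}\label{key}
|wG/\theta|\lesssim\|G\|_Y\,\big|\p_e(|w|m)\big| .
\end{equation}
Moreover, $|w|m$ vanishes at $x=-\infty$ and at $x=1/\nu$.

\emph{Step 2: the choice of $\lambda$.} Let $\Gamma$ be the part of the boundary where $x<1/\nu$, and set
\[
\ell_\nu(G)=\int_\Gamma\frac{wG}\theta\,d\zeta .
\]
By \eqref{key},
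\[
|\ell_\nu(G)|\lesssim R^{-3/2}|w(iR)|\,\|G\|_Y\lesssim R^{-3/2}e^{R^2/2}\|G\|_Y .
\]
When $\nu=0$ we can move $\Gamma$ down to the real line across the pole of $\chi$. This gives
\[
|\ell_0(\chi)|=2\pi|e^{-\zeta_0^2/2}|+O(1)\approx e^{R^2/2}.
\]
The bound \eqref{key} controls the tails of the integral $\ell_\nu(\chi)$ uniformly in $\nu$, so $\ell_\nu(\chi)\to\ell_0(\chi)$ as $\nu\to0$. Therefore $\lambda=\ell_\nu(G)/\ell_\nu(\chi)$ satisfies the required bound. Also $G_1=G-\lambda\chi$ satisfies $\|G_1\|_Y\lesssim\|G\|_Y$ and $\ell_\nu(G_1)=0$.

If $v\in X$ solves the equation for some $\lambda$, then $(wv)'=w(G-\lambda\chi)/\theta$, and $wv$ vanishes at both ends of $\Gamma$. This forces our value of $\lambda$, and it forces
\begin{equation}\label{formula}
v(\zeta)=\frac1{w(\zeta)}\int^\zeta\frac{wG_1}\theta\,d\zeta',
\end{equation}
where the integral starts at either end of $\Gamma$. Uniqueness follows.

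\emph{Step 3: the bound for $v$.} Formula \eqref{formula} defines a solution which is continuous on $\Omega_\nu$. At the corner $\zeta=1/\nu$ this is seen by integrating along segments. On the boundary we integrate from the left end of $\Gamma$ if $x\le0$, and from its right end if $x\ge0$. Then \eqref{key} yields $|v|\lesssim m\|G\|_Y$.

In the interior $v$ grows at most polynomially. To see this for $\nu=0$, integrate along the horizontal half-line leading away from the imaginary axis. For $\nu>0$, go up from $\zeta$ until the height is at least $2R$, then go left to infinity, and use $|w|=|\theta|^{1/\nu^2}e^{x/\nu}$. The Phragm\'en--Lindel\"of principle now extends the boundary estimate to $\Omega_\nu$.
\end{proof}

Next we solve the modified nonlinear problem
\begin{equation}\label{mod}
\theta v'-\zeta v=N_\nu(v)-\lambda\chi,\qquad \|v\|_X\le1 .
\end{equation}

\begin{prop}\label{nonlin}
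Let $M\ge1$, $R\ge R_0(M)$ and $\nu\le\nu_0(R)$.

a) If $\nu>0$, $\mu=i\beta$, $|\beta|\le2$ and $0<k\le M$, then \eqref{mod} has a unique solution, and $\lambda=\lambda_\nu(\beta,k)$ is continuous.

b) If $\nu=0$, $\mu\in\mathcal S$ and $|\kappa|<M$, then \eqref{mod} has a unique solution, and $\lambda=\lambda_0^R(\mu,\kappa)$ is holomorphic.

c) Fix $R$. Suppose that $\nu\to0$, $i\beta\to i\beta_0\in\mathcal S$, $0<k\le M$, and
\[
\gamma k(\nu/2)^{i\beta}\to\kappa,\qquad |\kappa|<M .
\]
Then $\lambda_\nu(\beta,k)\to\lambda_0^R(i\beta_0,\kappa)$.
\end{prop}

\begin{proof}
a) Let $\|v\|_X\le1$. Then $|v|\le\sigma/|\zeta|$ and $|\tilde v|\le\sigma/|\tz|$. Along upward vertical rays we therefore have
\[
\int|v|+|\tilde v|\lesssim\int|\zeta|^{-3/2}+|\tz|^{-3/2}\lesssim R^{-1/2}.
\]
Hence $|r|\lesssim M$, and $\nu r$ lies in the domain of analyticity of the coefficients. We also have $|P|\lesssim|\zeta|^{-1}$ and $|Q|\lesssim|\tz|^{-1}$. By \eqref{geom},
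\[
|\theta|\big(|\zeta|^{-2}+|P|^2+|Q|^2\big)+|\zeta|^{-1}+|\tz|^{-1}\lesssim\sigma^2,\qquad |\theta v|+|\theta\tilde v|\lesssim R^{-1}\sigma .
\]
Since $\sigma\lesssim R^{-1/2}$, we obtain $\|N_\nu(v)\|_Y\lesssim_MR^{-1/2}$. The same bounds, applied to differences, give
\[
\|N_\nu(v_1)-N_\nu(v_2)\|_Y\lesssim_MR^{-1/2}\|v_1-v_2\|_X .
\]
By Proposition \ref{lin}, problem \eqref{mod} is a fixed point problem for a contraction of the unit ball of $X$. For fixed $\nu$ the function $\log(\zeta/\tz)$ is bounded, so the contraction depends continuously on $(\beta,k)$.

b) Now $|W|\lesssim|\zeta|^{1/4}$, so $|N_0(v)|\lesssim M|\zeta|^{-3/4}\lesssim MR^{-1/4}\sigma$. The Lipschitz constant of $N_0$ is likewise $O(MR^{-1/4})$. The contraction is holomorphic in $(v,\mu,\kappa)$, and so its fixed point is holomorphic in $(\mu,\kappa)$.

c) The numbers $\lambda_\nu$ are bounded. The functions $v_\nu$ are locally bounded on $\Omega_0$, and by the equation so are their derivatives. Along a subsequence, $\lambda_\nu\to\lambda$ and $v_\nu\to v$ locally uniformly on $\Omega_0$, with $|v|\le|\zeta|^{-3/2}$.

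Consider the vertical ray from a fixed point of $\Omega_0$. For small $\nu$ we have $|\tz|\gtrsim\nu^{-1}+|\zeta|$ on it. Thus $|v_\nu|\lesssim|\zeta|^{-3/2}$ there, and $\int|\tilde v_\nu|\lesssim\nu^{1/2}$. Also $\tz^{-i\beta}=(\nu/2)^{i\beta}(1+o(1))$ on bounded sets. By dominated convergence, $rf_1(\nu r)\to\kappa W$. The terms of $N_\nu$ containing $f_2$ and $B$ tend to zero. So $(v,\lambda)$ solves \eqref{mod} with $\nu=0$, and the uniqueness in (b) identifies $\lambda$.
\end{proof}

\section{Self-similar profiles}\label{s4}

\subsection{The limiting equation}
We begin by checking that the zeros of $\lambda_0^R$ are intrinsic to \eqref{inner}.

\begin{lemma}\label{indep}
If $R_0(M)$ is large enough, then the zero set of $\lambda_0^R$ in $\mathcal S\times\{|\kappa|<M\}$ is the same for all $R\ge R_0(M)$.
\end{lemma}

\begin{proof}
Let $R<R'$. If $\lambda_0^R=0$, then restricting the solution to $\Omega_0^{R'}$ shows that $\lambda_0^{R'}=0$.

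Conversely, suppose that $\lambda_0^{R'}=0$, with solution $v$. On each half $\Omega_0^R\cap\{\pm\Re\zeta\ge0\}$ consider the equation
\[
v^\pm(\zeta)=-e^{\zeta^2/2}\int_\zeta^{\infty}e^{-\zeta'^2/2}N_0(v^\pm)\,d\zeta',
\]
where the integral is over the ray with direction $\pm e^{\mp i\vartheta}$. This ray stays in the same half, as does the vertical ray used to define $W$. On it \eqref{mono} and \eqref{key} hold, with $|w|$ decreasing. By the estimates in Proposition \ref{nonlin}(b), there is a unique holomorphic solution with $|v^\pm|\le|\zeta|^{-3/2}$.

The same uniqueness statement on the halves of $\Omega_0^{R'}$ shows that $v^\pm=v$ there. On the imaginary axis the pairs $(v^\pm,W^\pm)$ solve the same system of ordinary differential equations, and they agree above $iR'$. Hence they agree down to $iR$. By Morera's theorem they glue to a solution of \eqref{mod} on $\Omega_0^R$ with $\lambda=0$.
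\end{proof}

Letting $M\to\infty$, we obtain a closed set $\ZZ\subset\mathcal S\times\C$ which is locally the zero set of a holomorphic function.

\begin{prop}\label{zero}
The set $\ZZ$ contains no point $(\mu,0)$. It contains a point $(i\beta_0,\kappa_0)$ with $\beta_0\in(\frac12,1)$.
\end{prop}

\begin{proof}
Suppose that $(\mu,0)\in\ZZ$. Then $W''-\zeta W'+\mu W=0$, and $W$ and its derivatives grow at most polynomially on the line $\Im\zeta=R+1$. Differentiate the equation $j$ times and integrate against $e^{-\zeta^2/2}$ over this line. This gives
\[
(\mu-j)\int e^{-\zeta^2/2}W^{(j)}\,d\zeta=0,\qquad j\ge0 .
\]
Since $\mu\in\mathcal S$, every one of these integrals vanishes. After integration by parts, all the moments of $e^{-\zeta^2/2}W$ vanish. This function has Gaussian decay, so it is zero. But $W$ has no zeros, a contradiction.

Now define on the connected open set $\mathcal S$
\[
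\psi(\mu)=\sup\{-\log|\kappa|:(\mu,\kappa)\in\ZZ\},\qquad \sup\emptyset=-\infty .
\]
Because $\ZZ$ is closed and avoids $\kappa=0$, the function $\psi$ is upper semicontinuous and $\psi<+\infty$.

We claim that $\psi$ is subharmonic. Suppose that $\psi(\mu_1)=-\log|\kappa_1|$ is finite, with $(\mu_1,\kappa_1)\in\ZZ$. The function $\lambda_0^R(\mu_1,\cdot)$ is nonzero at $0$, so it vanishes to a finite order $l$ at $\kappa_1$. For $\mu$ near $\mu_1$, the function $\lambda_0^R(\mu,\cdot)$ has $l$ zeros near $\kappa_1$. By the argument principle their product $\pi(\mu)$ is holomorphic. Thus $\psi$ is bounded below near $\mu_1$ by the harmonic function $-l^{-1}\log|\pi|$, with equality at $\mu_1$. This gives the local submean inequality and proves the claim.

For $(\mu,\kappa)=(-1,-2)$ we have $N_0(0)=(-1-1+2)\zeta^{-2}=0$. So this point belongs to $\ZZ$, and $\psi(-1)\ge-\log2$. A subharmonic function on a domain which is not identically $-\infty$ cannot equal $-\infty$ on a whole line segment \cite[Chapter 3]{Ran}. Hence $\psi(i\beta_0)>-\infty$ for some $\beta_0\in(\frac12,1)$.
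\end{proof}

\subsection{Profiles in high dimensions}

\begin{prop}\label{high}
Under the hypotheses of Theorem \ref{t1}, for every large $d$ there is a profile with $|U|+|y||\nabla U|\le Cd^{-1/4}$, where $C$ is independent of $d$.
\end{prop}

\begin{proof}
Take $(\beta_0,\kappa_0)$ from Proposition \ref{zero}. Fix $M>1+2|\kappa_0|(1+|\gamma|^{-1})$ and $R=R_0(M)$. Let $D$ be a closed disc centered at $\kappa_0$, of radius less than $|\kappa_0|/2$, which contains no other zero of $\lambda_0^R(i\beta_0,\cdot)$. For $\kappa\in D$ set
\[
k(\kappa)=|\kappa/\gamma|,\qquad \beta_\nu(\kappa)=\frac{\arg(\kappa/\gamma)+2\pi j_\nu}{\log(\nu/2)} .
\]
Here $\arg$ is a continuous branch on $D$, and the integers $j_\nu$ are chosen so that $\beta_\nu\to\beta_0$ uniformly as $\nu\to0$. Then $\gamma k(\nu/2)^{i\beta_\nu}=\kappa$. By Proposition \ref{nonlin}, the continuous functions
\[
\kappa\longmapsto\lambda_\nu(\beta_\nu(\kappa),k(\kappa))
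\]
converge uniformly on $D$ to $\lambda_0^R(i\beta_0,\cdot)$. The limit has positive winding number on $\p D$. So for every small $\nu$ there are $\beta$ near $\beta_0$ and $k\in(0,M]$ with $\lambda_\nu(\beta,k)=0$.

For these parameters $v$ solves \eqref{veq}. With $U$ given by \eqref{ansatz}, $u^{ss}$ therefore solves \eqref{eq} for $x\ne0$. Since $v$ is bounded, $U$ is Lipschitz near $y=0$. By \eqref{solved} it satisfies an equation $\Delta U=F(y,U,\nabla U)$ with smooth $F$. Thus the origin is removable and $U$ is smooth, by elliptic regularity.

As a function of $\zeta$, $U$ is bounded and holomorphic in a conic neighborhood of the far part of the axis. Cauchy's estimates give the derivative bounds in \eqref{symb}, and the limit in \eqref{symb} is read off from \eqref{ansatz}. Finally, on the axis $|U|\lesssim\nu^{1/2}$ and $|\theta|\le\nu|\zeta|$, so
\[
|y||\nabla U|=2\nu^{-1}|\theta P||U|\lesssim|U| .\qedhere
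\]
\end{proof}

\subsection{Profiles in dimensions $d\ge3$}

\begin{prop}\label{low}
For each $d\ge3$ there is a smooth $b>0$ such that \eqref{eq} with $a=1$ has a profile without zeros.
\end{prop}

\begin{proof}
For $u=\sqrt\rho\,e^{i\phi}$ and $K=\rho^{-1}+4b$, the equation reads
\[
\rho_t+2\operatorname{div}(\rho\nabla\phi)=0,\qquad \phi_t+|\nabla\phi|^2=\tfrac12K\Delta\rho+\tfrac14K'|\nabla\rho|^2 .
\]
Let $z=|x|^2/4\tau$, $\rho=\varrho(z)$, $\phi=\beta\log\tau+\Phi(z)$ and $q=1+2\Phi'$. If $\varrho'\ne0$, the system is equivalent to
\begin{equation}\label{radial}
z(\varrho q)'=\tfrac d2\varrho(1-q),\qquad \big(z^dK(\varrho)\varrho'^2\big)'=z^{d-1}\varrho'\big(z(q^2-1)-4\beta\big).
\end{equation}
We take $\beta=\frac14$ and prescribe a function $m(z)$. Then \eqref{radial} is solved by
\begin{gather*}
q=\sqrt{1+\frac{1-m}z},\qquad \varrho=\frac1q\exp\Big(\frac d2\int_z^\infty\Big(1-\frac1q\Big)\frac{dz'}{z'}\Big),\\
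K(\varrho(z))=\frac{I(z)}{z^d\varrho'^2},\qquad I(z)=-\int_0^zz'^{\,d-1}\varrho'm\,dz' .
\end{gather*}
We must choose $m$ so that the last formula defines a smooth positive $K$.

Let $m=m_0+m_1$. Here $m_0$ is smooth and nonincreasing, equals $1-z^2$ near $0$, and vanishes for $z\ge1$. The smooth function $m_1$ will be supported in $[1,\infty)$, polynomial in $1/z$ for large $z$, and such that $|m_1|+|zm_1'|\lesssim\delta\ll1$. A direct computation gives
\[
-2q^2\,z\varrho'/\varrho=(q-1)\big((d-1)q-1\big)-m' .
\]
Since $d\ge3$, it follows that $\varrho'<0$ on $[0,\infty)$. Also $-z^2\varrho'\approx1$ for $z\ge1$, and $I(1)\approx1$, uniformly in $m_1$. Near infinity $\varrho$ is analytic in $1/z$. So $\varrho$ is a diffeomorphism of $[0,\infty]$ onto a compact interval in $(0,\infty)$.

The quotient $I/z^d$ is smooth and positive on $[0,1]$. It remains to arrange that $I>0$ for $z\ge1$, and that $z^{4-d}I$ is analytic in $1/z$ and positive at infinity. Fix a smooth $\omega$ which vanishes on $[0,1]$, is positive on $(1,\infty)$, and equals $z^{-2}$ for $z\ge2$.

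\emph{The case $d=3$.} Take $m_1=-\delta\omega(z/L)$ with $L\ge1$. Then $I(1)-I(\infty)\approx\delta L$. For small $\delta$, the intermediate value theorem gives an $L$ with $I(\infty)=0$. For this choice,
\[
I(z)=\int_z^\infty z'^2|\varrho'm_1|\,dz',\qquad z\ge1,
\]
which has the required properties.

\emph{The case $d=4$.} Take $m_1=0$. Then $I$ is a positive constant for $z\ge1$.

\emph{The case $d\ge5$.} Take $m_1=\delta\omega(z)(1+\eta z^{4-d})$, and expand $-z^2\varrho'=\sum_{j\ge0}r_jz^{-j}$ at infinity. The coefficients $r_j$ with $j\le d-4$ do not depend on $\eta$. Choose $\eta=-r_{d-4}/r_0$, which is bounded as $\delta\to0$. Then $I'$ has no $z^{-1}$ term. So $z^{4-d}I$ is analytic at infinity, with value $\delta r_0/(d-4)>0$. Moreover, $I'$ can be negative only on a bounded set, where it is $O(\delta)$. Hence $I>0$ for small $\delta$.

In each case $\Phi'=\frac1{4z}+O(z^{-2})$ is analytic in $1/z$ near infinity. So $U=\sqrt\varrho\,e^{i\Phi}$ satisfies \eqref{symb}. Finally, \eqref{radial} is invariant under
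\[
(K,\beta,\varrho(z),\Phi(z))\longmapsto(\Lambda^2K,\Lambda\beta,\varrho(z/\Lambda),\Lambda\Phi(z/\Lambda)).
\]
For large $\Lambda$ we have $b=\frac14(K-\rho^{-1})>0$ on the range of $\varrho$. Extend $b$ to a smooth positive function on $[0,\infty)$.
\end{proof}

\section{Energy estimates}\label{s5}

From here on $d$ is fixed, and constants may depend on it. We identify $\C$ with $\R^2$ and use the real $L^2$ inner product. Equation \eqref{eq} has the form $u_t=-i\HH(u)$, where $\HH$ is the gradient of $H/2$. Its principal part is $-G(u)\Delta u$, with
\[
G(u)=aI+4b\,u\otimes u>0,
\]
and its other terms are quadratic in $\nabla u$.

\begin{prop}\label{energy}
Let $J$ be an interval of length at most $1$. Let $u,\tilde u\in u_\infty+C^\infty(J;H^\infty)$ satisfy $u_t+i\HH(u)=0$ and $\tilde u_t+i\HH(\tilde u)=f$. Assume that
\[
\|u\|_{L^\infty W^{3,\infty}}+\|\tilde u\|_{L^\infty W^{3,\infty}}+\|f\|_{L^\infty W^{1,\infty}}\le M .
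\]
Then for $t,t'\in J$ and every integer $l\ge0$,
\begin{align}
\|(u-\tilde u)(t)\|_{H^1}&\lesssim_M\|(u-\tilde u)(t')\|_{H^1}+\|f\|_{L^1H^1},\label{diff}\\
\|u(t)-u_\infty\|_{H^{2l+1}}&\lesssim_{M,l}\|u(t')-u_\infty\|_{H^{2l+1}}.\label{tame}
\end{align}
Moreover, \eqref{eq} is locally uniquely solvable in $u_\infty+H^\infty$ in both time directions. The solution continues as long as its $W^{3,\infty}$ norm is bounded.
\end{prop}

\begin{proof}
Let $L$ be either the linearization $D\HH(u)$ or its average over the segment from $\tilde u$ to $u$. It is a symmetric operator. The quadratic form $\la Lw,w\ra$ is of first order in $w$, with positive definite leading part. Its coefficients and their time derivatives are bounded in terms of $M$. So for large $C$,
\[
E(w)=\la Lw,w\ra+C\|w\|_{L^2}^2\approx\|w\|_{H^1}^2 .
\]
Suppose that $w_t=-iLw+g$. Since $\la Lw,iLw\ra=0$ and $|\la Lw,iw\ra|\lesssim\|w\|_{H^1}^2$, we obtain
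\begin{equation}\label{E}
\Big|\frac d{dt}E(w)\Big|\lesssim_M\|w\|_{H^1}^2+\|w\|_{H^1}\|g\|_{H^1}.
\end{equation}
Taking $w=u-\tilde u$ proves \eqref{diff}. The choice $\tilde u=u_\infty$ gives \eqref{tame} for $l=0$.

For $l\ge1$ we take $w=\p_t^lu$. The equation converts time derivatives into sums of monomials
\[
F(u)\,\p^{\alpha_1}u\cdots\p^{\alpha_j}u,\qquad |\alpha_i|\ge1,\quad \textstyle\sum|\alpha_i|=N .
\]
By Moser's product inequality applied to $\nabla u$, such a monomial has $L^2$ norm $\lesssim_M\|\nabla u\|_{H^{N-j}}$. If $j=2$ and both $|\alpha_i|\ge2$, we may apply it to $\nabla^2u$ instead, and get the bound $\|\nabla^2u\|_{H^{N-4}}$.

Now $\p_t^lu-(iG)^l\Delta^lu$ is a sum of monomials with $N=2l$ and $j\ge2$. By interpolation,
\[
\|u-u_\infty\|_{H^{2l+1}}\approx_{M,l}\|w\|_{H^1}+\|u-u_\infty\|_{H^1}.
\]
Also $w_t=-iD\HH(u)w+g$, where $g$ involves at most two spatial derivatives of $u,\dots,\p_t^{l-1}u$. Thus $g$ and $\nabla g$ consist of monomials with $N\le2l+3$ and all $|\alpha_i|\le2l+1$. The two product bounds give $\|g\|_{H^1}\lesssim\|u-u_\infty\|_{H^{2l+1}}$. Hence \eqref{tame} follows from \eqref{E} and Gronwall's inequality.

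For existence, consider $u_t=-(i+\varepsilon)\HH(u)$ with $0<\varepsilon\le1$. The matrix $(i+\varepsilon)G$ has positive trace and determinant. So this system is parabolic in the sense of Petrovskii, and it has a local solution in $u_\infty+H^\infty$ which continues while its Sobolev norms are bounded; see \cite[Chapter 15]{Tay}. The above estimates hold forward in time, uniformly in $\varepsilon$, because the only new top order term in the derivative of $E$ is $-2\varepsilon\|Lw\|_{L^2}^2$.

They bound $u_t$ in $W^{3,\infty}$ in terms of $M$ and the data. By continuity the solutions exist, with uniform bounds, on a time interval independent of $\varepsilon$. We let $\varepsilon\to0$ and use compactness. The symmetry $u\mapsto\bar u(-t)$ handles the other time direction. Uniqueness and continuation follow from \eqref{diff} and \eqref{tame}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s6}

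Let $(\beta,U)$ be the profile from Proposition \ref{high} or \ref{low}. In the latter case define $h$ by $h'=\sqrt{2b}$. Let $\varphi$ be a radial cutoff which equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$, with $0\le\varphi\le1$ and $|\nabla\varphi|\le2$. We prescribe the final state
\[
u_*=A\varphi(x)|x|^{2i\beta},\qquad u_\infty=0 .
\]
For the variant without zeros we take instead $u_*=A\exp(2i\beta\varphi(x)\log|x|)$ and $u_\infty=A$. All functions below are radial and are regarded as functions of $\tau=-t$.

\subsection{An approximate solution}
By \eqref{symb}, $|\p_x^\alpha u^{ss}|\lesssim(|x|+\sqrt\tau)^{-|\alpha|}$. The equation then bounds all time derivatives of $u^{ss}$ away from $x=0$. So $u^{ss}$ is smooth up to $\tau=0$ for $x\ne0$, and its value there is $A|x|^{2i\beta}$.

On $\{x\neq0\}$, the equation determines from $u_*$ a unique formal Taylor series in $\tau$. By Borel's lemma there is a smooth function $u^b$ on $\{\tau\ge0,\ |x|\ge\frac14\}$ which has this series and equals $u_\infty$ for $|x|\ge3$. For $\frac14\le|x|\le1$, the functions $u^b$ and $u^{ss}$ agree to infinite order at $\tau=0$. Set
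\[
u^{app}=\varphi(2x)u^{ss}+(1-\varphi(2x))u^b .
\]
Then $f=u^{app}_t+i\HH(u^{app})$ is smooth, is supported in $\frac12\le|x|\le3$, and vanishes to infinite order at $\tau=0$. Furthermore,
\begin{equation}\label{app}
|\p_x^\alpha u^{app}|\lesssim(|x|+\sqrt\tau)^{-|\alpha|},\qquad 0<\tau\le1 .
\end{equation}

\subsection{The iteration scheme}
Let $\tau_j=2^{-j}$ and $T=\tau_{j_0}$, where $j_0$ is large. For $j\ge j_0$, define $u^j$ to equal $u^{app}$ for $\tau\le\tau_j$ and to solve \eqref{eq} for $\tau\ge\tau_j$. We prove by induction that $u^j$ exists on $(0,T]$ and satisfies
\begin{equation}\label{ind}
\|u^j-u^{app}\|_{L^\infty W^{3,\infty}}\le\sum_{j_0<i\le j}\tau_i .
\end{equation}
This is trivial for $j=j_0$. Assume it for $j$, and consider any interval $(0,T']$, $T'\le T$, on which $u^{j+1}$ exists and $\|u^{j+1}-u^{app}\|_{W^{3,\infty}}\le1$.

Rescale each dyadic time interval parabolically to unit length. By \eqref{app}, the hypothesis of Proposition \ref{energy} then holds for $u^j$ and $u^{j+1}$, with $M$ independent of $j$, $j_0$ and the interval. The estimates \eqref{diff} and \eqref{tame} are homogeneous. So on $[\tau_{i+1},\tau_i]$ they hold, with uniform constants, in the norms $\|(1-\tau_i\Delta)^{l/2}\cdot\|_{L^2}$.

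There are at most $j+1$ such intervals above $\tau_{j+1}$. Passing between the rescaled norms and the usual ones costs at most a power of $2^j$. Thus on $[\tau_{j+1},T']$ we have
\[
\|u^j-u_\infty\|_{H^l}+\|u^{j+1}-u_\infty\|_{H^l}\le C_l^{\,j}\qquad\text{for all }l .
\]
The difference $u^{j+1}-u^j$ vanishes at $\tau_{j+1}$, and it is forced only on $[\tau_{j+1},\tau_j]$, by $f$. Hence
\[
\|u^{j+1}-u^j\|_{H^1}\le C^j\sup_{\tau\le\tau_j}\|f\|_{H^1}\le C_N2^{-Nj}\qquad\text{for all }N .
\]
Interpolating between these two bounds, we get
\begin{equation}\label{cauchy}
\|u^{j+1}-u^j\|_{L^\infty H^l}\le C_{l,N}\,2^{-Nj}\qquad\text{for all }l,N,
\end{equation}
with constants independent of $j_0$ and $T'$.

If $j_0$ is large, Sobolev embedding gives $\|u^{j+1}-u^j\|_{L^\infty W^{3,\infty}}\le\tau_{j+1}$. So $u^{j+1}$ satisfies \eqref{ind} on $(0,T']$, and in particular $\|u^{j+1}-u^{app}\|_{W^{3,\infty}}\le T\le\frac12$. By continuity and the continuation criterion in Proposition \ref{energy}, we can take $T'=T$. This completes the induction.

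By \eqref{cauchy}, $u^j$ converges to a solution $u\in u_\infty+C^\infty((0,T];H^\infty)$. Since $u^{j+1}-u^j$ vanishes for $\tau\le\tau_{j+1}$, we also have
\begin{equation}\label{final}
\|u(\tau)-u^{app}(\tau)\|_{H^l}\lesssim_{l,N}\tau^N\qquad\text{for all }l,N .
\end{equation}

\subsection{The singularity}
By \eqref{final}, $u$ is bounded and converges to $u_*$ in $C^\infty_{loc}(\R^d\setminus\{0\})$. Also
\[
\tau^{1/2}\|\nabla u\|_{L^\infty}\to\|\nabla U\|_{L^\infty},
\]
and this limit is positive because $\beta\ne0$.

Decompose $u^{app}-u_\infty$ into pieces supported where $|x|+\sqrt\tau\approx2^{-j}$. By \eqref{app} these have $H^s$ norm $O(2^{-j(d/2-s)})$ for $s\ge0$. So $u-u_\infty$ is bounded in $H^s$ for $s<d/2$. On the other hand, $|x|^{2i\beta}$ has the same positive mean oscillation on every ball centered at the origin. Hence $u_*-u_\infty\notin H^{d/2}$, and weak compactness gives $\|u-u_\infty\|_{H^{d/2}}\to\infty$.

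Thus $u$ forms a spiral singularity, which proves Theorem \ref{t2}. In the variant with $|u_*|=|A|$, the modulus $|u|$ is bounded below once $T$ is decreased, because $|U|$ is bounded below.

It remains to prove \eqref{small} in the setting of Theorem \ref{t1}. For $|x|\le\frac12$ we have $u^{app}=u^{ss}$, which satisfies this bound by Proposition \ref{high}. For $|x|\ge\frac12$, the function $u^{app}$ converges in $C^1$ to $u_*$ and is constant for $|x|\ge3$. Here $|u_*|+|x||\nabla u_*|\le C|A|\le Cd^{-1/4}$, with $C$ independent of $d$. Finally, $w=u-u^{app}$ is radial, so for $d\ge3$ the radial Sobolev inequality gives
\[
|w|+|x||\nabla w|\lesssim\|w\|_{H^{d+2}}.
\]
By \eqref{final} this tends to zero with $\tau$. Decreasing $T$ yields \eqref{small} and completes the proof of Theorem \ref{t1}. \qed

\end{document}
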